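\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{times}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\numberwithin{equation}{section}
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Absorption of injective algebras]{Absorption of Injective Algebras \\
by a \\
Twisting Property of Semicircular Systems.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $B$ be an injective von Neumann algebra with separable predual, and let $\omega$ be any faithful normal state on $B$. Let $\Gamma$ be a free Araki-Woods factor with absolutely continuous spectrum. We prove that the free product $(B,\omega)*\Gamma$ is isomorphic to $\Gamma$. In particular, $\Gamma(\lambda+\delta_0,1)\cong\Gamma(\lambda,1)$ for the Lebesgue measure $\lambda$. Thus isomorphic free Araki-Woods factors need not admit an isomorphism preserving the free quasi-free states, and the joint spectral measure class is not an invariant of the factor. We find the same phenomenon for uncountably many factors with singular spectrum. As an application, we complete the classification of free Araki-Woods factors without singular continuous spectrum.
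\end{abstract}
\maketitle

\section{Operator-valued semicircular systems.}

\subsection{Standard forms.}

All von Neumann algebras below have separable predual. States and conditional expectations are faithful and normal.

Let $Q$ act in standard form on $L^2(Q)$ (see \cite{takesaki}), with right action $\eta x=Jx^*J\eta$. A state $\psi$ is represented by a vector $\psi^{1/2}$ in the positive cone, and
\[
\|\psi^{1/2}-\chi^{1/2}\|^2\leq\|\psi-\chi\|.
\]
For a unitary $u\in Q$ we put $\pi(u)\eta=u\eta u^*$. Then $\pi(u)\psi^{1/2}=(u\psi u^*)^{1/2}$, where $u\psi u^*=\psi(u^*\cdot u)$. If $Q$ has a distinguished state $\varphi$, we write $\Omega=\varphi^{1/2}$ and denote the modular operator and group by $\Delta$ and $\sigma_t$. Recall that $\Omega x=\Delta^{1/2}x\Omega$.

A conditional expectation $E:Q\to P$ identifies $L^2(P)$ with the closure of $P(\chi\circ E)^{1/2}$ in $L^2(Q)$. This subspace does not depend on the state $\chi$ of $P$, and it is a standard form of $P$.

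\subsection{Free Araki-Woods factors.}

By a \emph{representation} we mean a separable Hilbert space $H$ with a strongly continuous unitary group $U_t=e^{itL}$ and a conjugation $f\mapsto\bar f$ commuting with every $U_t$. Put $Sf=\overline{e^{L/2}f}$. The operators
\[
X(f)=\ell(f)+\ell(Sf)^*,\qquad f\in\operatorname{dom}S,
\]
on the full Fock space of $H$ generate Shlyakhtenko's \emph{free Araki-Woods algebra} $\Gamma(H)$ \cite{sh:quasifree}. The vacuum state is called the \emph{free quasi-free state}. It satisfies $\sigma_t(X(f))=X(U_tf)$, and free products with $\Gamma(H)$ are always taken with respect to it. One has $\Gamma(H\oplus K)=\Gamma(H)*\Gamma(K)$. The trivial representation of dimension $d$ gives $L^\infty[0,1]$ if $d=1$, and $L(\F_d)$ if $d\geq2$.

If $H\neq0$ has no eigenvectors, then the free quasi-free state has trivial centralizer. Moreover $(B,\omega)*\Gamma(H)$ is then a factor of type III$_1$ for every $(B,\omega)$, including $B=\C$ \cite{ueda}.

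We write $\Gamma(\mu,m)$ for $\Gamma(H)$ when $L$ has spectral measure class $\mu$ and multiplicity function $m$. Let $d(\mu,m)$ be the dimension of the closed span of the eigenvectors. Let $\Lambda(\mu)$ be the subgroup of $\R$ generated by the atoms of $\mu$. With $\lambda$ the Lebesgue measure, we put
\[
\cL=\Gamma(\lambda,\infty).
\]

The type III factors with purely atomic $\mu$ are classified by $\Lambda(\mu)$ \cite{sh:quasifree}. For general $\mu$ the main result is due to Houdayer, Shlyakhtenko and Vaes \cite[Theorem A, Corollaries B and C]{hsv}:

\begin{thm*}
{\rm(i)} Assume that $\mu$ has an atom different from $0$. If $\Gamma(\mu,m)\cong\Gamma(\mu',m')$, then some isomorphism preserves the free quasi-free states. In particular, the joint measure classes $\bigvee_{k\geq1}\mu^{*k}$ and $\bigvee_{k\geq1}\mu'^{*k}$ coincide.

{\rm(ii)} If in addition the continuous part of $\mu$ is equivalent to $\lambda$, then $\Gamma(\mu,m)$ depends only on $\Lambda(\mu)$.

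{\rm(iii)} All states on $\Gamma(\mu,m)$ have amenable centralizer iff $d(\mu,m)\leq1$.
\end{thm*}

It is natural to ask whether (i) holds for every $\mu$. This would reduce the classification of the factors to that of their states. The simplest test case is the pair $\Gamma(\lambda,1)$, $\Gamma(\lambda+\delta_0,1)$. These factors have isomorphic continuous cores \cite{sh:amalg,sh:mult}, and (iii) does not separate them. We shall see that they are isomorphic, although their states are not.

\subsection{Freeness from a subalgebra.}

Let $(Q,\varphi)$ be given, and put $M_H=(Q,\varphi)*\Gamma(H)$. In the free product Hilbert space, insert a copy of $\Omega\in L^2(Q)$ next to each letter from $H$ on any side where it has no neighbor from $L^2(Q)$. This gives the identification
\begin{equation}\label{eqn:fock}
L^2(M_H)=\bigoplus_{n\geq0}\cF_n,\qquad \cF_n=L^2(Q)\otimes\bigl(H\otimes L^2(Q)\bigr)^{\otimes n}.
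\end{equation}
The left action of $Q$ is on the first tensor factor, and the right action is on the last. We still have $X(f)=\ell(f)+\ell(Sf)^*$, where now $\ell(f)\eta=\Omega\otimes f\otimes\eta$. The group $\Delta^{it}$ acts diagonally, and $J$ reverses a tensor and conjugates its entries. Hence right multiplication by $X(g)$ has the form $r(g_1)+r(g_2)^*$, with $r(g)\eta=\eta\otimes g\otimes\Omega$.

If $P\subset Q$ is invariant under the modular group, then $L^2(P*\Gamma(H))$ is spanned by the tensors whose entries from $L^2(Q)$ lie in $L^2(P)$.

The $X(f)$ form a $Q$-valued semicircular system with covariance
\[
E_Q\bigl(X(g)^*aX(f)\bigr)=\varphi(a)\langle f,g\rangle.
\]
This covariance factors through the scalars. By the theorem of Nica, Shlyakhtenko and Speicher \cite{nss}, proved first for semicircular systems in \cite{sh:amalg}, such a factorization is equivalent to freeness from $Q$. The generators can therefore be changed in any way that keeps the covariance.

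\subsection{Change of generators.}

The next lemma is a form of the functoriality of operator-valued semicircular systems \cite{sh:semicirc}. We give the proof because we need the explicit unitary. Write $\cH_H=\cF_1=L^2(Q)\otimes H\otimes L^2(Q)$.

\begin{lem}\label{lem:change}
Let $H$ and $K$ be representations. Let $W:\cH_H\to\cH_K$ be a unitary which intertwines the left and right actions of $Q$, the groups $\Delta^{it}$, and the conjugations $J$. Define $\cW:L^2(M_H)\to L^2(M_K)$ by $\cW=1$ on $\cF_0$ and $\cW=W_1\cdots W_n$ on $\cF_n$, where $W_i$ is $W$ acting on the $i$-th copy of $H$ and its two neighbors. Then
\[
\cW M_H\cW^*=M_K.
\]
This isomorphism preserves the states and is the identity on $Q$.
\end{lem}

\begin{proof}
Since $W$ is a bimodule map, it belongs to $Q'\bar\otimes B(H,K)\bar\otimes Q$. On the tensor factor that they share, $W_i$ acts from the left and $W_{i+1}$ from the right. So the $W_i$ commute with each other. It follows that $\cW$ intertwines the two actions of $Q$, as well as $\Delta^{it}$ and $J$. It also follows that $A_f=\cW\ell(f)\cW^*$ is given by $A_f\eta=W_1(\Omega\otimes f\otimes\eta)$. Thus $A_f$ involves only the first tensor factor of $\eta$.

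Put $T=\cW X(f)\cW^*=A_f+A_{Sf}^*$, and let $\zeta=T\Omega$, $\zeta'=T^*\Omega$. Because $\cW$ intertwines the Tomita operators, $\zeta'=J\Delta^{1/2}\zeta$. Equivalently,
\begin{equation}\label{eqn:tomita}
\langle\Omega x,\zeta'\rangle=\langle\zeta,\Omega x^*\rangle,\qquad x\in M_K.
\end{equation}

We claim that $T\in M_K$. As $T$ commutes with the right action of $Q$, it is enough to show that it commutes with the operator $R$ of right multiplication by $z=X(g)$, for $g\in K$ in the domain of $S$. Since $T$ acts at the left end of a tensor and $R$ at the right end, $[T,R]$ vanishes on $\cF_n$ for $n\geq1$ and maps $\cF_0$ to itself. For $a,b\in Q$ we have
\[
\langle TR(\Omega a),\Omega b\rangle=\langle\Omega azb^*,\zeta'\rangle,\qquad
\langle RT(\Omega a),\Omega b\rangle=\langle\zeta,\Omega bz^*a^*\rangle.
\]
These agree by (\ref{eqn:tomita}), which proves the claim.

Hence $\cW M_H\cW^*\subset M_K$. The same argument for $W^*$ gives equality. Finally, $\cW\Omega=\Omega$.
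\end{proof}

As a first use of the lemma, we reduce absolutely continuous spectra to a single convenient case.

\begin{prop}\label{prop:ac}
If $H\neq0$ has absolutely continuous spectrum, there is a state-preserving isomorphism $\Gamma(H)\cong\cL$.
\end{prop}

\begin{proof}
Split $H=H'\oplus H''$ into nonzero representations, and let $Q=\Gamma(H')$. The continuous core $c(Q)$ is a factor of type II$_\infty$.

Let $K\neq0$ be a unitary representation of $\R$ with absolutely continuous spectrum and multiplicity function $m_K$. Put
\[
d_\pm(K)=\int m_K(a)e^{\pm a}\,da\in(0,\infty].
\]
Embed $K$ in $L^2(\R)\otimes\ell^2$. On $L^2(Q)\otimes L^2(\R)\otimes\ell^2$, the left action of $Q$ and the diagonal flow generate a multiple of the standard form of $c(Q)$. Their commutant is the factor $c(Q)'\bar\otimes B(\ell^2)$. It contains the projection onto $L^2(Q)\otimes K$, whose trace is one of the two numbers $d_\pm(K)$. So this number determines $L^2(Q)\otimes K$ as a left $Q$-module with a flow. Applying $J$, we see that the other number determines the right module $K\otimes L^2(Q)$ with its flow.

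Consequently $\cH_K\cong\cH_{K'}$, as bimodules with a flow, whenever $d_+(K)=d_+(K')$ or $d_-(K)=d_-(K')$. Let $K'$ be the spectral subspace of $L^2(\R)$ for the interval $(-\infty,\log d_+(K))$. Then $d_+(K')=d_+(K)$ and $d_-(K')=\infty$. Hence $\cH_K\cong\cH_{K'}\cong\cH_{L^2(\R)}$, independently of $K$.

Apply this to the positive spectral subspaces of $H''$ and of $L^2(\R)\otimes\ell^2$. We get a unitary $W_0$ between the corresponding bimodules, and $W=W_0\oplus JW_0J$ satisfies the hypotheses of Lemma \ref{lem:change}. Therefore $\Gamma(H)\cong\Gamma(H')*\cL=\cL$, with the states preserved.
\end{proof}

\subsection{Twisting by a unitary.}

By a \emph{clock} for $(Q,\varphi)$ and $H$ we mean the following data.

\begin{itemize}
\item A standard measure space $Y$ with a nonsingular flow $y\mapsto y+t$.
\item An identification $H=L^2(Y)$, under which the conjugation is the usual one and $(U_tf)(y)=a(t,y)f(y-t)$ for some function $a$.
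\item A measurable family $(\alpha_y)_{y\in Y}$ of $\varphi$-preserving automorphisms of $Q$ with $\alpha_{y+t}=\sigma_t\circ\alpha_y$.
\end{itemize}
The basic example is $Y=\R$ and $\alpha_y=\sigma_y$, which is available for every $Q$.

For a unitary $u\in Q$, let $\Pi_u$ be the unitary on (\ref{eqn:fock}) which acts by $\pi(u)$ on every copy of $L^2(Q)$ and trivially on every copy of $H$. If $u$ is in the centralizer of $\varphi$, then $\Pi_u$ implements the automorphism $\operatorname{Ad}u*\operatorname{id}$. For other $u$ this free product of automorphisms is not defined. A clock provides a substitute, by a variant of Fell's absorption principle.

\begin{lem}\label{lem:twist}
Assume that a clock is given. Let $u_k\in Q$ be unitaries with
\begin{equation}\label{eqn:slow}
\|\alpha_y(u_k)\Omega-u_k\Omega\|\to0\qquad\text{for almost every }y\in Y.
\end{equation}
Then there are unitaries $\Theta_k$ on $L^2(M_H)$ such that $\Theta_kM_H\Theta_k^*=M_H$ and $\Theta_k-\Pi_{u_k}\to0$ strongly.
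\end{lem}

\begin{proof}
Fix $u=u_k$ and put $c(y)=\alpha_y(u)$. View $\cH_H$ as $L^2(Y;L^2(Q)\otimes L^2(Q))$, and let $W$ act in the fiber over $y$ by
\[
\eta_0\otimes\eta_1\mapsto\eta_0c(y)^*\otimes c(y)\eta_1.
\]
This is a unitary bimodule map which commutes with $J$. It commutes with $\Delta^{it}$ because $\sigma_t(c(y-t))=c(y)$. Let $\cW$ be given by Lemma \ref{lem:change}, and put $\Theta_k\eta=u(\cW\eta)u^*$. Then $\Theta_k$ normalizes $M_H$.

On $\cF_n$, in the fiber over $(y_1,\dots,y_n)$, the unitary $\Pi_u^*\Theta_k$ is
\[
\eta_0\otimes\dots\otimes\eta_n\mapsto
\eta_0d_1^*\otimes d_1\eta_1d_2^*\otimes\dots\otimes d_n\eta_n,\qquad d_i=u^*\alpha_{y_i}(u).
\]
On $\cF_0$ it is the identity. By (\ref{eqn:slow}), $u_k^*\alpha_y(u_k)\Omega\to\Omega$ for almost every $y$. Since $\Omega$ is cyclic for $Q'$, these unitaries tend to $1$ strongly, and so do their conjugates by $J$. Dominated convergence gives $\Pi_{u_k}^*\Theta_k\to1$ strongly.
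\end{proof}

\section{Absorption of a subalgebra.}

\subsection{Automorphisms vs.\ isomorphisms.}

The following approximate intertwining argument is a non-tracial version of a criterion of Shlyakhtenko \cite[Section 1.1]{sh:iso}, who abstracted it from OpenAI's proof that the free group factors are isomorphic \cite{openai}. No state is required to be preserved.

\begin{lem}\label{lem:intertwine}
Let $N\subset M$ be an inclusion with expectation. Assume that for all finite sets $F\subset L^2(N)$, $G\subset L^2(M)$ and all $\varepsilon>0$ there is a unitary $\Theta$ on $L^2(M)$ with $\Theta M\Theta^*=M$ and
\[
\|\Theta\eta-\eta\|<\varepsilon\quad(\eta\in F),\qquad
\dist(\Theta\xi,L^2(N))<\varepsilon\quad(\xi\in G).
\]
Then $N\cong M$.
\end{lem}

\begin{proof}
Choose dense sequences $(\eta_i)$ in $L^2(N)$ and $(\xi_i)$ in $L^2(M)$. We construct unitaries $V_n$ normalizing $M$, and increasing finite sets $F_n\subset L^2(N)$ containing $\eta_1,\dots,\eta_n$, such that
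\[
\dist(\xi_i,V_nF_n)<2^{-n}\quad(i\leq n),\qquad
\|V_{n+1}\eta-V_n\eta\|<2^{-n}\quad(\eta\in F_n).
\]
Start with $V_0=1$ and $F_0=\emptyset$. Given $V_n$ and $F_n$, apply the hypothesis to $F=F_n$, $G=\{V_n^*\xi_i:i\leq n+1\}$ and $\varepsilon=2^{-n-1}$. Put $V_{n+1}=V_n\Theta^*$. Form $F_{n+1}$ by adding to $F_n$ the vector $\eta_{n+1}$ and the projections onto $L^2(N)$ of the vectors $V_{n+1}^*\xi_i$, $i\leq n+1$.

The restrictions of the $V_n$ to $L^2(N)$ converge strongly to an isometry $V$. For $i\leq n$, the distance from $\xi_i$ to the range of $V$ is at most $3\cdot2^{-n}$. So $V:L^2(N)\to L^2(M)$ is unitary.

Let $x$ belong to $N$ or to $JNJ$. Then $x$ leaves $L^2(N)$ invariant, and for $\eta\in L^2(N)$,
\[
\|V_nxV_n^*V\eta-Vx\eta\|\leq\|x\|\,\|V\eta-V_n\eta\|+\|V_nx\eta-Vx\eta\|\to0.
\]
Hence $VNV^*\subset M$ and $V(JNJ)V^*\subset M'$. On $L^2(N)$ the algebra $JNJ$ is the commutant of $N$. Taking commutants in the second inclusion gives $VNV^*\supset M$.
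\end{proof}

We combine this with the twisting lemma. The point is that $B$ need only be moved by an \emph{inner} automorphism of a subalgebra; the twist then undoes its effect on the remaining generators.

\begin{prop}\label{prop:criterion}
Let $H=\bigoplus_{j\geq1}H_j$ be a sum of representations, and let $\omega$ be a state on $B$. Put
\[
P_n=\Gamma\Bigl(\bigoplus_{j>n}H_j\Bigr),\qquad Q_n=(B,\omega)*P_n.
\]
Assume that for every $n\geq1$ there are a clock for $Q_n$ and $H_1\oplus\dots\oplus H_n$, and unitaries $u_k\in Q_n$, such that as $k\to\infty$:
\begin{enumerate}
\item[(a)] $\|\alpha_y(u_k)\Omega-u_k\Omega\|\to0$ for almost every $y$;
\item[(b)] $\|\pi(u_k)\Omega-\Omega\|\to0$;
\item[(c)] $\dist(\pi(u_k)\eta,L^2(P_n))\to0$ for every $\eta\in L^2(B)$.
\end{enumerate}
Then $(B,\omega)*\Gamma(H)\cong\Gamma(H)$.
\end{prop}

\begin{proof}
Let $N=\Gamma(H)$, $M=(B,\omega)*N$ and $N_n=\Gamma(H_1\oplus\dots\oplus H_n)$. Fix $n$, and use (\ref{eqn:fock}) for the decomposition $M=Q_n*N_n$. The subspaces
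\[
L^2(N_n),\qquad L^2(B*N_n),\qquad L^2(N)
\]
are spanned by the elementary tensors whose entries from $L^2(Q_n)$ lie in $\C\Omega$, in $L^2(B)$, and in $L^2(P_n)$, respectively. So (b) gives $\Pi_{u_k}\eta\to\eta$ for $\eta\in L^2(N_n)$, and (c) gives $\dist(\Pi_{u_k}\xi,L^2(N))\to0$ for $\xi\in L^2(B*N_n)$.

By (a) and Lemma \ref{lem:twist}, both statements remain true when $\Pi_{u_k}$ is replaced by suitable unitaries $\Theta_k$ normalizing $M$. The increasing unions of the spaces $L^2(N_n)$ and $L^2(B*N_n)$ are dense in $L^2(N)$ and $L^2(M)$. Thus Lemma \ref{lem:intertwine} applies.
\end{proof}

\subsection{Injective algebras.}

Injectivity enters only through the following consequence of the classification of injective factors.

\begin{lem}\label{lem:approx}
Let $B$ be injective, let $G\subset L^2(B)$ be finite, and let $\varepsilon>0$. There are a finite-dimensional unital subalgebra $B_0\subset B$ and a conditional expectation $E:B\to B_0$ such that $\dist(\eta,L^2(B_0))<\varepsilon$ for all $\eta\in G$.
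\end{lem}

\begin{proof}
If $B$ is finite, it is generated by an increasing sequence of finite-dimensional subalgebras \cite{connes}, and we use the trace-preserving expectations. As expectations can be composed, it is enough in general to find a \emph{finite} subalgebra $B_0$ with the stated properties. Such a subalgebra is automatically injective.

Let $B$ be a factor. By the theorems of Connes, Krieger and Haagerup \cite{connes,krieger,haagerup}, $B$ is the von Neumann algebra $L(\mathcal R)$ of a nonsingular equivalence relation which is an increasing union of subrelations $\mathcal R_n$ with finite classes. The subalgebras $L(\mathcal R_n)$ are finite, they generate $B$, and they are invariant under the modular group of the canonical state. Any of them with $n$ large will do.

In general, write $B=\int^\oplus B_x\,dx$ over the center, and $\eta=\int^\oplus\eta_x\,dx$ for $\eta\in G$. For almost every $x$, the factor case gives a finite-dimensional subalgebra $B_{0,x}$ with expectation such that $\dist(\eta_x,L^2(B_{0,x}))\leq\varepsilon'\|\eta_x\|$ for all $\eta\in G$. Such a choice is described by a finite system of matrix units and a state whose modular group has them as eigenvectors. The requirements on these data are Borel, so the choice can be made measurably in $x$. Then $B_0=\int^\oplus B_{0,x}\,dx$ is a finite subalgebra with expectation, and $\dist(\eta,L^2(B_0))\leq\varepsilon'\|\eta\|$. Take $\varepsilon'$ small enough.
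\end{proof}

We shall also use the Connes--St{\o}rmer theorem \cite{cs}: for states $\psi,\rho$ on a factor of type III$_1$, the infimum of $\|u\psi u^*-\rho\|$ over all unitaries $u$ is zero.

\begin{lem}\label{lem:move}
Let $Q$ be a factor of type III$_1$ with a state $\varphi$. Let $B,P\subset Q$ be subalgebras with $\varphi$-preserving expectations $E_B,E_P$. Assume that $B$ is injective and that $P$ is a factor of type III$_1$. Then there are unitaries $u_k\in Q$ with
\[
\|\pi(u_k)\Omega-\Omega\|\to0,\qquad
\dist(\pi(u_k)\eta,L^2(P))\to0\quad(\eta\in L^2(B)).
\]
\end{lem}

\begin{proof}
Fix $\varepsilon>0$ and a finite set $G\subset L^2(B)$ containing $\Omega$. Take $B_0$ and $E$ from Lemma \ref{lem:approx}, and put $\psi=\varphi\circ E\circ E_B$. Then $L^2(B_0)=B_0\psi^{1/2}$, so we may choose $b_\eta\in B_0$ with
\[
\|\eta-b_\eta\psi^{1/2}\|<\varepsilon,\qquad\eta\in G.
\]
The vector functional of the projection of $\Omega$ onto $L^2(B_0)$ is within $2\varepsilon$ of $\varphi$, and it is invariant under $E\circ E_B$. Hence $\|\psi-\varphi\|\leq4\varepsilon$.

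Choose a unital embedding $\iota:B_0\to P$ and an expectation $E':P\to\iota(B_0)$. Put $\rho=\psi\circ\iota^{-1}\circ E'\circ E_P$. By the Connes--St{\o}rmer theorem in $P$, we may conjugate $\iota$ and $E'$ by a unitary of $P$ so that $\|\rho-\varphi\|<\varepsilon$. Note that $\rho^{1/2}\in L^2(P)$.

We claim that for every $\delta>0$ there is a unitary $u\in Q$ with
\[
ubu^*=\iota(b)\quad(b\in B_0),\qquad\|u\psi u^*-\rho\|<\delta.
\]
Since $Q$ is a factor of type III, $\iota$ is implemented by a unitary of $Q$. In proving the claim we may therefore assume that $\iota$ is the identity. Then $\psi$ and $\rho$ agree on $B_0$, and each is preserved by an expectation onto $B_0$. Choose matrix units $e^i_{ab}$ of $B_0$ which diagonalize the density of $\psi|_{B_0}$, and put $w^i_a=\psi(e^i_{aa})$. For both $\chi=\psi$ and $\chi=\rho$ we have
\[
\chi(x)=\sum_{i,a}\frac{w^i_a}{w^i_1}\,\chi(e^i_{1a}xe^i_{a1}),\qquad x\in Q.
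\]
The restrictions of $\psi$ and $\rho$ to the type III$_1$ factor $e^i_{11}Qe^i_{11}$ have the same mass. So a unitary $v_i$ of this corner conjugates the first arbitrarily close to the second. The unitary $u=\sum_{i,a}e^i_{a1}v_ie^i_{1a}$ commutes with $B_0$ and proves the claim.

For this $u$ we get $\|\pi(u)\Omega-\Omega\|^2\leq\|u\varphi u^*-\varphi\|\leq5\varepsilon+\delta$. Moreover, for $\eta\in G$,
\[
\|\pi(u)\eta-\iota(b_\eta)\rho^{1/2}\|
\leq\varepsilon+\bigl\|\iota(b_\eta)\bigl(\pi(u)\psi^{1/2}-\rho^{1/2}\bigr)\bigr\|
\leq\varepsilon+\|b_\eta\|\,\delta^{1/2},
\]
and $\iota(b_\eta)\rho^{1/2}\in L^2(P)$. Since $\delta$ is chosen after the $b_\eta$, the lemma follows from the separability of $L^2(B)$.
\end{proof}

\subsection{The absorption theorem.}

We now come to the main result. Its tracial counterpart is Dykema's theorem that $B*L(\F_\infty)\cong L(\F_\infty)$ for finite hyperfinite $B$ \cite{dykema}. For almost periodic states, identifications of free products with free Araki-Woods factors are given in \cite{sh:quasifree,hn}. Those arguments use eigenoperators of the modular group, and the free quasi-free state of $\cL$ has none apart from the scalars.

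\begin{thm}\label{thm:main}
Let $B$ be an injective von Neumann algebra with separable predual, and let $\omega$ be any faithful normal state on $B$. Let $H\neq0$ be a representation with absolutely continuous spectrum. Then
\[
(B,\omega)*\Gamma(H)\cong\Gamma(H)\cong\cL.
\]
Conversely, if $\omega$ is a trace on a von Neumann algebra $B$ and $(B,\omega)*\Gamma(H)\cong\Gamma(H)$, then $B$ is injective.
\end{thm}

Thus the free product remembers neither the state, nor the center, nor the type, nor the flow of weights of $B$. Every injective algebra is a freely complemented subalgebra of the single factor $\cL$.

\begin{proof}
By Proposition \ref{prop:ac} we may assume that $H=\bigoplus_{j\geq1}H_j$, where each $H_j=L^2(\R)$ is the regular representation. We check the hypotheses of Proposition \ref{prop:criterion}.

Fix $n$. Take $Y=\R\times\{1,\dots,n\}$, with translation in the first variable, and $\alpha_{(t,j)}=\sigma_t$. This is a clock for $Q_n$ and $H_1\oplus\dots\oplus H_n$. Both $P_n$ and $Q_n$ are factors of type III$_1$. So Lemma \ref{lem:move} gives unitaries $u_k\in Q_n$ satisfying (b) and (c). By (b),
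\[
\|(\Delta^{1/2}-1)u_k\Omega\|=\|\Omega u_k-u_k\Omega\|=\|\Omega-\pi(u_k)\Omega\|\to0.
\]
Hence the spectral measures of $\log\Delta$ in the unit vectors $u_k\Omega$ converge weakly to $\delta_0$. It follows that
\[
\|\sigma_t(u_k)\Omega-u_k\Omega\|=\|(\Delta^{it}-1)u_k\Omega\|\to0
\]
for every $t$, which is (a).

For the converse, note that $B$ lies in the centralizer of the free product state. This centralizer is amenable by part (iii) of the theorem of \cite{hsv}. It has a conditional expectation onto $B$, so $B$ is injective.
\end{proof}

\begin{cor}\label{cor:exotic}
The factors $\Gamma(\lambda+\delta_0,1)$ and $\Gamma(\lambda,1)$ are isomorphic. No isomorphism between them preserves the free quasi-free states, and their joint measure classes are different.
\end{cor}

\begin{proof}
We have $\Gamma(\lambda+\delta_0,1)=L^\infty[0,1]*\Gamma(\lambda,1)$, so Theorem \ref{thm:main} applies. The centralizer of the first state contains $L^\infty[0,1]$, while that of the second is trivial. Only the first joint measure class has an atom.
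\end{proof}

So the hypothesis in part (i) of the theorem of \cite{hsv} cannot be dropped. Corollary \ref{cor:exotic} also supplies the case that was missing from the following classification.

\begin{cor}\label{cor:classification}
Assume that the continuous parts of $\mu$ and $\mu'$ are nonzero and absolutely continuous. Then $\Gamma(\mu,m)\cong\Gamma(\mu',m')$ iff one of the following holds:
\begin{enumerate}
\item $d(\mu,m)\leq1$ and $d(\mu',m')\leq1$;
\item $d(\mu,m)\geq2$, $d(\mu',m')\geq2$, and $\Lambda(\mu)=\Lambda(\mu')$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $H_a$ be the closed span of the eigenvectors, and let $d=\dim H_a$. By Proposition \ref{prop:ac}, $\Gamma(\mu,m)\cong\Gamma(H_a)*\cL$.

If $d\leq1$, this is $\cL$ by Theorem \ref{thm:main}. If $d\geq2$ and $\Lambda(\mu)=\{0\}$, then $\Gamma(H_a)=L(\F_d)$, which does not depend on $d\in\{2,3,\dots,\infty\}$ by \cite{openai}. If $\Lambda(\mu)\neq\{0\}$, the factor depends only on $\Lambda(\mu)$ by part (ii) of the theorem of \cite{hsv}.

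Conversely, part (iii) of that theorem separates $d\leq1$ from $d\geq2$. If one of the groups $\Lambda(\mu)$, $\Lambda(\mu')$ is nontrivial, part (i) shows that they are equal, since they are the sets of atoms of the joint measure classes.
\end{proof}

Recall that for $\dim H\geq2$, Connes' invariant $\tau(\Gamma(H))$ is the weakest topology on $\R$ that makes $t\mapsto U_t$ strongly continuous (see \cite{vaes}). It is the usual topology for the factors in Corollary \ref{cor:classification}, and it is not when $\mu$ is purely atomic. The purely atomic case is covered by \cite{sh:quasifree} and \cite{openai}. Hence all free Araki-Woods factors without singular continuous spectrum are now classified.

\subsection{Singular spectrum.}

One might expect Corollary \ref{cor:exotic} to be special to the Lebesgue measure. It is not: Proposition \ref{prop:criterion} needs only that each initial part of $H$ carries a clock for the rest.

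\begin{thm}\label{thm:singular}
There are representations $H$ with the following properties.
\begin{enumerate}
\item The spectral measure of $H$ has no atoms, and all its convolution powers are singular.
\item For every finite hyperfinite $B$ with a tracial state $\omega$, one has $(B,\omega)*\Gamma(H)\cong\Gamma(H)$. In particular, adding a one-dimensional trivial representation to $H$ does not change the factor.
\end{enumerate}
These representations give uncountably many non-isomorphic factors $\Gamma(H)$.
\end{thm}

\begin{proof}
\emph{The representation.} Let $\T=\R/2\pi\mathbb Z$, and write $|\theta|$ for the distance from $\theta$ to $0$. Put $w_{j,k}=\lfloor2^{k/j}\rfloor$ for $k\geq j$, and $w_{j,k}=0$ for $k<j$. The functions
\[
\xi_{j,k}(\theta)=(2w_{j,k}+1)^{-1/2}\sum_{|p|\leq w_{j,k}}e^{ip\theta}
\]
are real unit vectors of $L^2(\T)$, and they are nonzero almost everywhere. Let $m_j$ be the product over $k\geq1$ of the probability measures $|\xi_{j,k}|^2\,d\theta/2\pi$, and put
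\[
H_j=L^2(\T^{\mathbb N},m_j)=\bigotimes_{k\geq1}\bigl(L^2(\T),\xi_{j,k}\bigr),\qquad\xi_j=\bigotimes_k\xi_{j,k}.
\]

Translation by $\theta$ moves $\xi_{j,k}$ by at most $w_{j,k}|\theta|$. So if $y\in\T^{\mathbb N}$ satisfies $\sum_kw_{j,k}|y_k|<\infty$, the tensor product of the translations by the $y_k$ is a unitary $\rho_j(y)$ on $H_j$. It commutes with complex conjugation, it implements translation by $y$ on $L^\infty(\T^{\mathbb N},m_j)$, and
\begin{equation}\label{eqn:rho}
\|\rho_j(y)\xi_j-\xi_j\|\leq\sum_kw_{j,k}|y_k|.
\end{equation}
Put $y(t)=(2^{-k^2}t)_{k\geq1}$ and $U_t=\bigoplus_j\rho_j(y(t))$ on $H=\bigoplus_jH_j$.

The spectral measure of $\xi_j$ is the law of $\sum_{k\geq j}2^{-k^2}p_k$, where the $p_k$ are independent and uniform on the integers in $[-w_{j,k},w_{j,k}]$. It is supported in an interval that shrinks to $0$ as $j\to\infty$. Now replace an initial segment of the factors of $\xi_j$ by characters of $\T$. The resulting vectors span $H_j$, and their spectral measures are translates of the laws of tails of the same series. By L\'evy's theorem on infinite convolutions, these laws have no atoms.

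Let $t_r=2\pi\cdot2^{r^2}$. Then $y(t_r)_k=0$ for $k\leq r$, and $\sum_{k>r}2^k|y(t_r)_k|\to0$. So $U_{t_r}\to1$ strongly, and the same holds for all tensor powers of $U$. By the Riemann--Lebesgue lemma, none of these has an absolutely continuous part. This proves (1).

\emph{The clocks.} Fix $n$, and consider the Borel subgroup
\[
G_n=\Bigl\{y\in\T^{\mathbb N}:\sum_k2^{k/(n+1)}|y_k|<\infty\Bigr\}.
\]
It contains the line $y(\R)$. The usual bound on the Fej\'er kernel gives
\[
m_j\{y:|y_k|>k^2/w_{j,k}\}\leq\pi k^{-2},\qquad k\geq j.
\]
By the Borel--Cantelli lemma, $m_j(G_n)=1$ for $j\leq n$. On the other hand, $\rho_j(y)$ is defined for all $y\in G_n$ when $j>n$, and (\ref{eqn:rho}) gives
\begin{equation}\label{eqn:almostinvariant}
\lim_{j\to\infty}\|\rho_j(y)\xi_j-\xi_j\|=0,\qquad y\in G_n.
\end{equation}

Let $Y$ be the disjoint union of the spaces $(G_n,m_j)$, $j\leq n$, with the flow of translations by $y(t)$. Let $\alpha_y$ be the automorphism of $Q_n$ which is the identity on $B$ and sends $X(f)$ to $X(\rho_j(y)f)$ for $f\in H_j$, $j>n$. Since $\omega$ is a trace, $\alpha_{y+y(t)}=\sigma_t\circ\alpha_y$. So this is a clock for $Q_n$ and $H_1\oplus\dots\oplus H_n$.

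\emph{The unitaries.} For $j>n$ let $h_j$ be the normalization of $\xi_j+S\xi_j$. Then $Sh_j=h_j$, so $s_j=X(h_j)$ is a standard semicircular element of $P_n$. Because the spectral support of $\xi_j$ shrinks to $0$, we have $\|h_j-\xi_j\|\to0$ and $\|s_j\Omega-\Omega s_j\|\to0$. By (\ref{eqn:almostinvariant}), $\|\alpha_y(s_j)-s_j\|\to0$ for every $y\in Y$.

The algebra $B$ and the elements $s_j$, $s_{j+1}$ are free. They define a state-preserving embedding $\kappa_j:B*L(\F_2)\to Q_n$ which is the identity on $B$ and maps $L(\F_2)$ into $P_n$. For all $x\in B*L(\F_2)$ and $y\in Y$,
\begin{equation}\label{eqn:kappa}
\|\kappa_j(x)\Omega-\Omega\kappa_j(x)\|\to0,\qquad
\|\alpha_y(\kappa_j(x))\Omega-\kappa_j(x)\Omega\|\to0
\end{equation}
as $j\to\infty$. Indeed, if $x$ is a word in $B$ and the two semicircular generators, this follows from the Leibniz rule. The general case follows by density, because each of the vectors appearing in (\ref{eqn:kappa}) has norm $\|x\|_2$.

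Let $B_k$ be an increasing sequence of finite-dimensional subalgebras generating $B$. The factor $L(\F_2)$ contains a trace-preserving copy of $B_k$. Hence the II$_1$ factor $B*L(\F_2)$ has a unitary $v_k$ with $v_kB_kv_k^*\subset L(\F_2)$. By (\ref{eqn:kappa}) we can choose $j$ so large that $u_k=\kappa_j(v_k)$ satisfies $\|\pi(u_k)\Omega-\Omega\|<2^{-k}$, and also $\|\alpha_y(u_k)\Omega-u_k\Omega\|<2^{-k}$ outside a subset of $Y$ of measure $2^{-k}$. This gives conditions (a) and (b) of Proposition \ref{prop:criterion}.

If $b\in B_l$ and $k\geq l$, then $u_kbu_k^*\in P_n$. So $\pi(u_k)b\Omega=(u_kbu_k^*)\pi(u_k)\Omega$ is within $2^{-k}\|b\|$ of $L^2(P_n)$. This gives (c), and (2) follows.

\emph{Non-isomorphism.} The argument applies equally to the rescaled group $t\mapsto U_{at}$, for any $a>0$. If the factors for $a$ and $b$ are isomorphic, they have the same $\tau$-invariant, so $b/a$ belongs to the Borel set
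\[
C=\{c>0:U_{ct_r}\to1\text{ strongly as }r\to\infty\}.
\]
Let $C'\subset C$ be a bounded Borel set and $f\in H$ a unit vector. The integral $\int_{C'}\langle U_{ct_r}f,f\rangle\,dc$ tends to $\lambda(C')$ by dominated convergence. It tends to $0$ by the Riemann--Lebesgue lemma, since the spectral measure of $f$ has no atom at $0$. Thus $\lambda(C)=0$. Each isomorphism class occurs for only a null set of parameters $a$, so there are uncountably many classes.
\end{proof}

We do not classify the factors with singular continuous spectrum. Theorem \ref{thm:singular} shows that any such classification must identify some factors whose free quasi-free states are not isomorphic.

\providecommand{\bysame}{\leavevmode\hbox to3em{\hrulefill}\thinspace}

\end{document}
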